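\documentclass[a4paper,12pt,centertags]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\uno}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quasicrystalline Gibbs states]
  {Quasicrystalline Gibbs states for a nearest neighbour model in three dimensions}
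\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We construct a translation invariant nearest neighbour Hamiltonian on
  $\Z^d$, $d\geq3$, with finitely many states per site, that has no periodic
  pure phase at any sufficiently low temperature. Every periodic Gibbs state
  has a Bragg peak at an irrational wave vector, and there is a circle of
  Gibbs states in which all local expectations are quasi-periodic. The model
  comes from the Gaussian representation of a ferromagnet, with the Gaussian
  field exchanged for a finitely valued field having the same low moments.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the existence of quasicrystals in classical equilibrium
statistical mechanics. We look at Hamiltonians of the form
\begin{equation}\label{e:H}
  H(\eta)=\sum_{x\in\Z^d}\sum_{j=1}^d\Phi_j(\eta_x,\eta_{x+e_j}),
\end{equation}
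where every $\eta_x$ belongs to a finite set $\Ac$. The interaction is the
same at each site, so one might expect that some of its pure phases, that is
of its extremal Gibbs states, are periodic.

Aperiodic tilings show that the corresponding expectation for ground states
is wrong. Whether an interaction of finite range can lack periodic pure
phases at \emph{positive} temperature has been asked since the discovery of
quasicrystals \cite{SBGC84,Rad87,Mie90}. Non-periodic order is known for
interactions of infinite range \cite{EM90,EMZ98}, and for a finite range
model in four dimensions \cite{TM25}. To our knowledge the question has
remained open in three dimensions.

We answer it in the affirmative for every $d\geq3$. We exhibit a Hamiltonian
\eqref{e:H}, with $\Phi_j$ taking the values $0,1,2$, such that for all
large $\beta$ no extremal Gibbs state is periodic. The phases that make up
any periodic Gibbs state are spirals with a wave vector $k$ such that
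$\e^{\im k\cdot y}\neq1$ for all $y\in\Z^d\setminus\{0\}$. Thus they have no
period in any direction.

Our use of a Gaussian representation follows the study of point vortices by Geldhauser and
Romito \cite{GR18}, who build on \cite{BPP87}. They write the Gibbs weight as
a Gaussian average of a product of one-particle factors. They then exchange
these factors, one at a time, for Gaussian ones with the same first two
moments, and use a regularization to keep the total error small. We use the
first step, and one that resembles the second, in order to design a model. We start from the Gaussian
representation of a ferromagnet with a continuous symmetry, and we exchange
the Gaussian variables for finitely valued ones. If the one-site factor is
regularized to a polynomial and enough moments are matched, the exchange
produces no error at all. The finite state model then inherits a hidden
action of the circle, which is spontaneously broken in dimension three.
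\bigskip

Three sections follow. Section~\ref{s:model} reviews earlier work and builds
the model. The theorems are stated in Section~\ref{s:main}, together with
comments on their scope, and are proved in Section~\ref{s:proofs}.

Our notation is the following. We identify $\C$ with $\R^2$. Thus $z\cdot w$
is the real scalar product, the gradient of a real function on $\C$ is a
complex number, and the degree of a polynomial in $z$ is its total degree in
$\operatorname{Re}z$ and $\operatorname{Im}z$. A standard complex Gaussian
has independent $N(0,1)$ real and imaginary parts, and $\E$ always denotes a
Gaussian expectation. The edge $\{x,x+e_j\}$ of $\Z^d$ is written $(x,j)$,
and $\Lambda_L=\{0,\dots,L-1\}^d$. Translations act by
$(T_y\eta)_x=\eta_{x+y}$ and $(T_y\mu)(F)=\mu(F\circ T_y)$, where $\mu(F)$ is
the integral of $F$. A function is local if it depends on finitely many
coordinates.

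\section{The model}\label{s:model}

Throughout the paper $d\geq3$ is fixed.

\subsection{Generalities on non-periodic order}

\subsubsection{Gibbs states}\label{s:gibbs}

A Gibbs state at inverse temperature $\beta$ is a probability measure whose
conditional distributions on finite sets are proportional to
$\e^{-\beta H}$. It is \emph{periodic} if it is invariant under a subgroup
of $\Z^d$ of finite index. We use the following facts, valid for translation
invariant finite range interactions with finitely many states
\cite[Chapters 4, 5 and 7]{Geo11}. The Gibbs states form a compact convex
set that contains a translation invariant element. Conditioning a Gibbs
state on a tail event of positive probability gives a Gibbs state. A Gibbs
state is extremal if and only if it is trivial on tail events, and every
Gibbs state is a mixture of extremal ones.

Non-periodic extremal states are easy to find in models that also have
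periodic ones, for instance in a stack of independent planar Ising models.
The problem is to make non-periodicity unavoidable.

\subsubsection{Earlier work}

Lattice gases without periodic ground states were obtained from aperiodic
tiles by Radin \cite{Rad85}. For a model of this kind Mi\k{e}kisz
\cite{Mie90} proved that the possible periods of the phases diverge as the
temperature goes to zero. Breaking of periodicity at a fixed positive
temperature was proved for summable interactions in \cite{EM90}, and for a
three dimensional interaction with exponential decay in \cite{EMZ98}. The
closest result to ours is due to Taati and Mi\k{e}kisz \cite{TM25}. They
stabilize an aperiodic tiling of the plane by error correction in two
additional directions, and obtain a finite range model on $\Z^4$.

In the physical literature, quasi-periodic phases are predicted for three
dimensional random tilings \cite{Hen91}, and for models with competing
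interactions such as the ANNNI model \cite{Bak82}. The contour analysis of
the latter \cite{DS85} produces periodic phases.

Some ingredients of our construction have precedents. Spin models with
continuous and with discrete symmetry can share a partition function when
the weights are polynomial \cite{DMNS81}. Discretized rotators have a
continuum of phases, with an effective interaction of infinite range
\cite{EKO11}. The encoding of weights as multiplicities of symbols is due to
Burton and Steif \cite{BS94}.

\subsection{The Gaussian system}

On a finite graph, attach to the edges independent standard complex
Gaussians $g_e$, and set $\zeta_x=\sum_{e\ni x}g_e$. For any vectors
$S_x\in\C$,
\[
  \exp\Bigl(\frac12\sum_{\{x,y\}}|S_x+S_y|^2\Bigr)
    =\E\prod_x\e^{\zeta_x\cdot S_x},
\]
where the sum is over edges. This is the counterpart, for an attractive
interaction, of \cite[Lemma 4.3]{GR18}. If the $S_x$ have a fixed length,
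the left-hand side is a multiple of the Gibbs weight of the plane rotator.
On the right-hand side the sites are decoupled, and integration over the
$S_x$ leaves
\begin{equation}\label{e:gauss}
  \E\prod_xP(\zeta_x),
\end{equation}
with $P$ a radial function. We take \eqref{e:gauss} as the starting point,
and feel free to choose $P$.

On $\Z^d$, turning the variable on the edge $(x,j)$ by the angle $k\cdot x$
transforms ferromagnetic order into a spiral, and the model remains
translation invariant. Irrational wave vectors are therefore easy to get
with continuous spins. With finitely many spin values the rotational
symmetry is lost, and nothing seems to prevent the spiral from locking to a
rational wave vector.

\subsection{The regularized system}\label{s:regularized}

We remove this obstacle by choosing a polynomial for $P$. Let
$\epsilon\in[0,1]$, and set
\begin{equation}\label{e:P}
  n=13(1+200d^2)^2,\qquad
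  P_0(\xi)=\Bigl(1+\frac{|\xi|^2}n\Bigr)^n,\qquad
  P=P_0+\epsilon.
\end{equation}
Then \eqref{e:gauss} involves only finitely many moments of each $g_e$.

\begin{lemma}\label{l:quadrature}
  There is a probability measure $\nu_0$, with rational weights on finitely
  many rational points of $[-5\sqrt n,5\sqrt n]$, whose moments up to order
  $4n+1$ are those of $N(0,1)$.
\end{lemma}
\begin{proof}
  The Gauss--Hermite rule with $K=4n+2$ nodes has positive weights and is
  exact up to degree $2K-1$. Its nodes are the eigenvalues of the symmetric
  tridiagonal matrix with zero diagonal and off-diagonal entries
  $\sqrt1,\dots,\sqrt{K-1}$. Hence they are bounded by $2\sqrt K<5\sqrt n$.
  Move the nodes slightly to rational points, and determine new weights from
  the moments of order $0,\dots,K-1$. This is a Vandermonde system with
  rational data. Its solution is rational, and it is positive by continuity.
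\end{proof}

Let $\nu=\nu_0\otimes\nu_0$, seen as a measure on $\C$, and let $\Sc$ be its
support. Fix any $k\in\R^d$. The \emph{spin system} has a variable
$s_{x,j}\in\Sc$ on each edge of $\Z^d$. Define
\begin{equation}\label{e:xi}
  \xi_x=\sum_{j=1}^d\bigl(s_{x,j}+\e^{\im k_j}s_{x-e_j,j}\bigr),
  \qquad\text{so that}\qquad |\xi_x|^2\leq200d^2n.
\end{equation}
A Gibbs state of the spin system is a measure such that, for every finite
set $B$ of edges, the conditional law of the spins in $B$ given the others
is proportional to
\[
  \prod_xP(\xi_x)\prod_{e\in B}\nu(ds_e),
\]
where $x$ ranges over the endpoints of the edges in $B$. Since $P\geq1$,
this is a translation invariant model of finite range with finitely many
states.

\subsubsection{Back to nearest neighbour interactions}\label{s:tiles}

The spin system is a model at one temperature, and its interaction is not a
pair interaction. We now embed it, for all low temperatures at once, in a
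model of the form \eqref{e:H}.

Choose Gaussian primes $\pi_1,\dots,\pi_d$ whose norms are distinct primes
congruent to $1$ modulo $4$, and take $\e^{\im k_j}=\pi_j/\bar\pi_j$. For
$d=3$ one may use
\[
  \e^{\im k_1}=\frac{3+4\im}5,\qquad
  \e^{\im k_2}=\frac{5+12\im}{13},\qquad
  \e^{\im k_3}=\frac{15+8\im}{17}.
\]
By unique factorization in $\Z[\im]$,
\begin{equation}\label{e:irrational}
  \e^{\im k\cdot y}\neq1\qquad\text{for all }y\in\Z^d\setminus\{0\}.
\end{equation}
With this choice $P_0(\xi_x)$ takes rational values. Fix an integer $Q\geq1$
such that $f=QP_0(\xi_x)$ is integer valued, and regard $f$ as a function on
$\Sc^{2d}$ of the spins $(s_{x,j})_j$ and $(s_{x-e_j,j})_j$. Let $N=|\Sc|$
and $\Sc_*=\Sc\cup\{*\}$, where $*$ is a new symbol.

\begin{lemma}\label{l:tiles}
  There are integers $C_0\geq0$ and $m(u)\geq0$, $u\in\Sc_*^{2d}$, such that
  for all $s\in\Sc^{2d}$ and $q\in[0,1]$,
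  \[
    \sum_um(u)\,q^{\#\{i:\,u_i\neq s_i\}}=(1-q)^{2d}f(s)+C_0R(q),
  \]
  where $R(q)=(1+Nq)^{2d}-(1+(N-1)q)^{2d}$.
\end{lemma}
\begin{proof}
  For $a\in\Sc_*$ and $b\in\Sc$ let $w_a(b)$ be $1$ if $a=b$, and $q$
  otherwise. Then $w_a(b)-w_*(b)=(1-q)\uno_{\{a=b\}}$, so
  \[
    (1-q)^{2d}f(s)
      =\sum_{a\in\Sc^{2d}}f(a)\prod_i\bigl(w_{a_i}(s_i)-w_*(s_i)\bigr)
      =\sum_{u\in\Sc_*^{2d}}c(u)\prod_iw_{u_i}(s_i).
  \]
  The integers $c(u)$ do not depend on $q$ or $s$, and $c(u)=f(u)>0$ when
  $u$ contains no star. Let $C_0=\max|c|$. Put $m(u)=c(u)+C_0$ if $u$
  contains a star, and $m(u)=c(u)$ otherwise. The sum of
  $\prod_iw_{u_i}(s_i)$ over the $u$ that contain a star equals $R(q)$ for
  every $s$.
\end{proof}

Let $\Bc$ be a finite set with a map to $\Sc$ that sends the uniform law to
$\nu$. Let $\Tc$ be a finite set of \emph{tiles}, with a map to $\Sc_*^{2d}$
under which $u$ has $m(u)$ preimages. The alphabet is $\Ac=\Bc^d\times\Tc$.
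A symbol $\eta_x$ determines spins $s_{x,1},\dots,s_{x,d}$, and its tile
determines colours $(u^+_{x,j})_j$, $(u^-_{x,j})_j$ in $\Sc_*$. The
interaction counts the mismatches between a spin and the two tiles next to
it,
\begin{equation}\label{e:Phi}
  \Phi_j(\eta_x,\eta_{x+e_j})
    =\uno_{\{u^+_{x,j}\neq s_{x,j}\}}+\uno_{\{u^-_{x+e_j,j}\neq s_{x,j}\}}.
\end{equation}
Put $q=\e^{-\beta}$. By Lemma~\ref{l:tiles}, summing the Boltzmann factor
over the tile at $x$ gives
\begin{equation}\label{e:sumtile}
  Q(1-q)^{2d}\bigl(P_0(\xi_x)+\epsilon(\beta)\bigr),
  \qquad\epsilon(\beta)=\frac{C_0R(q)}{Q(1-q)^{2d}}.
\end{equation}
Since $R(0)=0$, there is $\beta_0>0$ such that $\epsilon(\beta)\in[0,1]$ for
all $\beta\geq\beta_0$.

\section{Main results}\label{s:main}

We first give two theorems on the spin system, valid for every wave vector,
and then their consequence for the Hamiltonian \eqref{e:H}. The order
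parameter is the Fourier amplitude
\begin{equation}\label{e:M}
  M=\lim_{L\to\infty}\frac1{L^d}\sum_{x\in\Lambda_L}\e^{-\im k\cdot x}s_{x,1}.
\end{equation}
The existence and the value of this limit are tail measurable, and
\begin{equation}\label{e:eigen}
  M\circ T_y=\e^{\im k\cdot y}M.
\end{equation}

\begin{theorem}[Long range order]\label{t:lro}
  Let $k\in\R^d$ and $\epsilon\in[0,1]$. Under every periodic Gibbs state of
  the spin system, almost surely the limit \eqref{e:M} exists and
  $|M|\geq2$.
\end{theorem}

This is proved in Section~\ref{s:lro}.

\begin{remark}
  In a translation invariant state $\mu$, the spectral measure of the field
  $(s_{x,1})$ has an atom of mass $\mu(|M|^2)$ at $k$. So the theorem
  provides a Bragg peak of intensity at least $4$. It holds for all periodic
  Gibbs states, not only for those obtained with special boundary
  conditions.
\end{remark}

Although rotations do not act on the spins, they act on the Gibbs states.
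This is the key to the next result, proved in Section~\ref{s:qp}.

\begin{theorem}[Quasi-periodic states]\label{t:qp}
  Let $k\in\R^d$ and $\epsilon\in[0,1]$. The spin system has Gibbs states
  $\mu_\theta$, $\theta\in\R/2\pi\Z$, with the following properties. For
  every local function $F$ there is a trigonometric polynomial $p_F$ such
  that
  \[
    \mu_\theta(F\circ T_x)=p_F(\theta+k\cdot x)
    \qquad\text{for all }\theta\text{ and all }x\in\Z^d.
  \]
  Moreover $\mu_\theta(s_{x,1})=A\,\e^{\im(\theta+k\cdot x)}$, with a
  constant $A\geq1$.
\end{theorem}

We can now state the answer to the question of the introduction. Its proof
is in Section~\ref{s:nn}.

\begin{theorem}[A nearest neighbour quasicrystal]\label{t:nn}
  Let $d\geq3$, and let $H$ be the Hamiltonian \eqref{e:H} with the finite
  alphabet, the wave vector and the interaction \eqref{e:Phi} of
  Section~\ref{s:tiles}. The following hold for every
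  $\beta\in[\beta_0,\infty)$.
  \begin{enumerate}
    \item No extremal Gibbs state is periodic.
    \item Every periodic Gibbs state is a mixture of extremal states $\mu$
      in which $M$ is a constant with $|M|\geq2$, and whose translates
      $T_y\mu$, $y\in\Z^d$, are mutually singular. There are uncountably
      many such extremal states.
    \item There are Gibbs states $\mu_\theta$ with the properties listed in
      Theorem~\ref{t:qp}, for all local functions $F$ of $\eta$.
  \end{enumerate}
\end{theorem}

\begin{remark}[Zero temperature]
  The configurations of zero energy form a nearest neighbour subshift of
  finite type. It is strongly irreducible, because any choice of spins can
  be completed with matching tiles. Its measures of maximal entropy have
  uniform conditional distributions \cite{BS94}, so their spins form Gibbs
  states with $\epsilon=0$. By Theorem~\ref{t:lro} and \eqref{e:eigen}, none
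  of them is weakly mixing.
\end{remark}

\begin{remark}[Scope]
  The order is selected by entropy, as in the random tiling picture of
  \cite{Hen91}. The model does have periodic configurations of zero energy,
  and we say nothing on the thermal stability of a given aperiodic tiling.
  The alphabet is very large. The interaction is specially chosen, and we do
  not claim stability under perturbations of $H$ other than changes of
  temperature. The method gives no information on the problem in dimension
  two.
\end{remark}

\section{Proofs of the main results}\label{s:proofs}

We begin with four lemmas. The first is the exchange step.

\begin{lemma}\label{l:exchange}
  Let $F$ be a polynomial in $r$ complex variables, of degree at most $4n+1$
  in each. Then $\int F\,d\nu^{\otimes r}=\E F(g_1,\dots,g_r)$, where the
  $g_i$ are independent standard complex Gaussians.
\end{lemma}
\begin{proof}
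  Replace the variables one at a time. By Lemma~\ref{l:quadrature} no
  replacement changes the integral.
\end{proof}

Set $\sigma=\nabla\log P$, that is
\begin{equation}\label{e:sigma}
  \sigma(\xi)=\frac{P_0(\xi)}{P_0(\xi)+\epsilon}\,\frac{2\xi}{1+|\xi|^2/n},
\end{equation}
and write $\sigma_x=\sigma(\xi_x)$. Note that
$\sigma(\e^{\im\theta}\xi)=\e^{\im\theta}\sigma(\xi)$.

\begin{lemma}\label{l:P}
  For all $\xi,v\in\C$,
  \[
    P(\xi+v)\geq P(\xi)\,\e^{\sigma(\xi)\cdot v-|v|^2/8},
    \qquad \log P(\xi)\leq\log2+|\xi|^2.
  \]
  Moreover $|\sigma_x|\geq|\xi_x|/(1+200d^2)$ in every spin configuration.
\end{lemma}
\begin{proof}
  With $r=|\xi|^2/n$, the Hessian of $\log P_0$ has eigenvalues $2/(1+r)$
  and $2(1-r)/(1+r)^2$. Both are at least $-1/4$. The function
  $t\mapsto\log(\e^t+\epsilon)$ is convex with derivative in $(0,1]$. Hence
  the Hessian of $\log P$ is also at least $-1/4$, and the first bound
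  follows from Taylor's formula. The second follows from
  $P\leq2P_0\leq2\e^{|\xi|^2}$. The last follows from \eqref{e:sigma},
  \eqref{e:xi} and $\epsilon\leq P_0$.
\end{proof}

\begin{lemma}\label{l:ibp}
  Under any Gibbs state of the spin system,
  \[
    \frac1{L^d}\sum_{x\in\Lambda_L}\e^{-\im k\cdot x}(s_{x,1}-2\sigma_x)
    \longrightarrow0\qquad\text{in }L^2.
  \]
\end{lemma}
\begin{proof}
  Let $D_x=s_{x,1}-\sigma_x-\e^{-\im k_1}\sigma_{x+e_1}$. Given the other
  spins, $s=s_{x,1}$ has law proportional to $W(s)\,\nu(ds)$, where
  $W=P(\xi_x)P(\xi_{x+e_1})$ has degree at most $4n$ in $s$. By
  Lemma~\ref{l:exchange} and Gaussian integration by parts,
  \[
    \int sW\,d\nu=\int\nabla W\,d\nu
      =\int\bigl(\sigma_x+\e^{-\im k_1}\sigma_{x+e_1}\bigr)W\,d\nu.
  \]
  So $D_x$ has zero mean given the spins other than $s_{x,1}$. If $|x-y|>2$
  then $D_y$ does not depend on $s_{x,1}$, and $D_x$, $D_y$ are orthogonal.
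  As the $D_x$ are bounded, the average of $\e^{-\im k\cdot x}D_x$ over
  $\Lambda_L$ tends to zero in $L^2$. It differs from the average in the
  statement by $O(1/L)$.
\end{proof}

The last lemma concerns the Gaussian system \eqref{e:gauss} on the torus
$\Torus_L=(\Z/L\Z)^d$, with $L\geq4$ even. A \emph{flow} is a complex
function $h_{xy}=-h_{yx}$ of ordered pairs of neighbours. We set
$\Div h(x)=\sum_yh_{xy}$, we let $\|h\|^2$ be the sum of $|h_{xy}|^2$ over
unordered edges, and we define
\[
  Z_L(h)=\E\prod_{x\in\Torus_L}P\bigl(\zeta_x+\Div h(x)\bigr).
\]
The first bound below is a form of the Gaussian domination of Fr\"ohlich,
Simon and Spencer \cite{FSS76}, and the proof follows the reflection argument
of \cite{FILS78}. Infrared bounds for related polynomial models are due to
Salmhofer and Seiler \cite{SS91}.

\begin{lemma}\label{l:domination}
  For every flow $h$ we have $Z_L(h)\leq\e^{\|h\|^2/2}Z_L(0)$. Moreover
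  $\log Z_L(0)\geq2nL^d$.
\end{lemma}
\begin{proof}
  Let $Y(h)=\e^{-\|h\|^2/2}Z_L(h)$. Consider a reflection $\vartheta$ of the
  torus in a pair of parallel hyperplanes through midpoints of edges. It
  exchanges two halves $\Torus^+$, $\Torus^-$, and it fixes each edge of the
  set $E_0$ of edges that join them. For $e=\{x,y\}\in E_0$ with
  $x\in\Torus^+$, put $a_e=h_{xy}$. This edge contributes $g_e+a_e$ to the
  argument of $P$ at $x$, and $g_e-a_e$ to the argument at $y$. Integrating
  over the edges inside the two halves gives
  \[
    Z_L(h)=\int F_+(g+a)\,F_-(g-a)\,\varphi(g)\,dg.
  \]
  Here $\varphi$ is the standard Gaussian density on $\C^{E_0}$, and the
  positive function $F_\pm$ depends only on the values of $h$ inside
  $\Torus^\pm$. We have
  \[
    \varphi(g)=\e^{|a|^2/2}\sqrt{\varphi(g+a)\,\varphi(g-a)},
  \]
  so the Cauchy--Schwarz inequality yields
  \[
    Z_L(h)\leq\e^{|a|^2/2}\Bigl(\int F_+^2\varphi\Bigr)^{1/2}
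      \Bigl(\int F_-^2\varphi\Bigr)^{1/2}
      =\e^{|a|^2/2}\sqrt{Z_L(h^+)Z_L(h^-)}.
  \]
  The flow $h^\pm$ agrees with $h$ inside $\Torus^\pm$, vanishes on $E_0$,
  and satisfies $h^\pm_{\vartheta x\,\vartheta y}=h^\pm_{xy}$. Since
  $\|h\|^2=|a|^2+\frac12(\|h^+\|^2+\|h^-\|^2)$, we get
  $Y(h)^2\leq Y(h^+)Y(h^-)$.

  The function $Y$ is positive and continuous, and it vanishes at infinity
  because $Z_L$ is a polynomial. Among its maximizers pick one, $h$, that is
  non-zero on the fewest edges. If $h\neq0$, choose the reflection so that
  $a\neq0$. Then both $h^+$ and $h^-$ are maximizers, and one of them is
  non-zero on fewer edges than $h$. This is a contradiction, so
  $Y\leq Y(0)$.

  For the lower bound, shift each $g_e$ by $b=\sqrt{n/d}$ and apply Jensen's
  inequality. As there are $dL^d$ edges,
  \[
    L^{-d}\log Z_L(0)\geq\E\log P_0(\zeta_0+2db)-\tfrac12db^2.
  \]
  The function $\log P_0$ is subharmonic and the law of $\zeta_0$ is
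  rotation invariant. Hence the right-hand side is at least
  \[
    \log P_0(2db)-\tfrac n2=n\bigl(\log(1+4d)-\tfrac12\bigr)\geq2n.\qedhere
  \]
\end{proof}

\subsection{Proof of Theorem~\ref{t:lro}}\label{s:lro}

Let $\mu$ be a translation invariant Gibbs state of the spin system. We
transfer Lemma~\ref{l:domination} to $\mu$ at a cost of the order of the
boundary. Chessboard estimates were transferred to general Gibbs states in a
similar spirit in \cite{BK06}. Below $L\geq4$ is a power of two, and $C$
denotes constants that do not depend on $L$.

Identify $\Lambda_L$ with $\Torus_L$. For $x\in\Lambda_L$, assign to the edge
$\{x,x+e_j\}$ of the torus the variable
\[
  g_{x,j}=\e^{-\im k\cdot x}s_{x,j},
\]
and let $\zeta_x$ be the sum of these variables over the edges of the torus
at $x$. By \eqref{e:xi},
\begin{equation}\label{e:gauge}
  \zeta_x=\e^{-\im k\cdot x}\xi_x
\end{equation}
whenever all coordinates of $x$ are non-zero. Thus \eqref{e:gauge} fails at
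no more than $dL^{d-1}$ sites.

The product $\prod_xP(\zeta_x+\Div h(x))$ has degree at most $4n$ in each
spin. If the spins are replaced by independent standard Gaussians, the
$g_{x,j}$ are also independent standard Gaussians. So
Lemma~\ref{l:exchange} gives the exact identity
\begin{equation}\label{e:exact}
  \int\prod_{x\in\Lambda_L}P\bigl(\zeta_x+\Div h(x)\bigr)\prod_e\nu(ds_e)
    =Z_L(h),
\end{equation}
where $e$ ranges over the edges $(x,j)$ with $x\in\Lambda_L$. Let $\mu_L$ be
the probability measure $Z_L(0)^{-1}\prod_xP(\zeta_x)\prod_e\nu(ds_e)$ on
these spins. Their conditional law under $\mu$, given all the others, has a
weight that differs from $\prod_xP(\zeta_x)$ in $O(L^{d-1})$ factors, each
between $1$ and $C$. Therefore, for every function $X$ of these spins,
Jensen's inequality gives
\begin{equation}\label{e:transfer}
  \mu(X)\leq\log\mu(\e^X)\leq\log\mu_L(\e^X)+CL^{d-1}.
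\end{equation}

We first show that $\sigma_0$ is large. Take $X=-\sum_x\log P(\zeta_x)$, for
which $\mu_L(\e^X)=Z_L(0)^{-1}$. Divide \eqref{e:transfer} by $L^d$ and let
$L\to\infty$. By \eqref{e:gauge} and Lemma~\ref{l:domination},
$\mu(\log P(\xi_0))\geq2n$. Lemma~\ref{l:P} then gives
$\mu(|\xi_0|^2)\geq2n-\log2\geq n$, and by the choice of $n$,
\begin{equation}\label{e:large}
  \mu(|\sigma_0|^2)\geq\frac n{(1+200d^2)^2}=13.
\end{equation}

We next bound the fluctuations of $\tilde\sigma_x=\sigma(\zeta_x)$, one scale
at a time. Regard $\C^{\Lambda_L}$ as a real Euclidean space, with scalar
product $\langle\cdot,\cdot\rangle$. By Lemma~\ref{l:P}, formula
\eqref{e:exact} and Lemma~\ref{l:domination}, if $v=\Div h$ then
\begin{equation}\label{e:subgauss}
  \mu_L\bigl(\e^{\langle v,\tilde\sigma\rangle}\bigr)
    \leq\e^{\|v\|^2/8}\,\frac{Z_L(h)}{Z_L(0)}
    \leq\e^{\|v\|^2/8+\|h\|^2/2}.
\end{equation}
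For $l\geq1$ with $\ell=2^l\leq L$, let $V_l$ be the space of functions that
are constant on each dyadic cube of side $\ell/2$ and have zero sum on each
dyadic cube of side $\ell$. These spaces are mutually orthogonal, and
$\dim V_l\leq2(2L/\ell)^d$. Let $\Pi_l$ be the orthogonal projection on
$V_l$.

The graph Laplacian of a cube of side $\ell$ has spectral gap
$4\sin^2(\pi/2\ell)\geq4/\ell^2$. Given $v\in V_l$, we solve the Poisson
equation in each such cube and take the gradient. This gives a flow $h$ with
$\Div h=v$ and $\|h\|^2\leq\ell^2\|v\|^2/4$. Hence \eqref{e:subgauss} implies
\[
  \mu_L\bigl(\e^{\langle v,\tilde\sigma\rangle}\bigr)
    \leq\e^{\ell^2\|v\|^2/4},\qquad v\in V_l.
\]
Take $v=G/\ell$, with $G$ a standard Gaussian vector in $V_l$, and average
over $G$. We obtain
\[
  \mu_L\bigl(\e^{\|\Pi_l\tilde\sigma\|^2/(2\ell^2)}\bigr)
    \leq\E\,\e^{\|G\|^2/4}=2^{\frac12\dim V_l}.
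\]
By \eqref{e:transfer}, for each fixed $l$,
\begin{equation}\label{e:scale}
  \limsup_{L\to\infty}L^{-d}\mu\bigl(\|\Pi_l\tilde\sigma\|^2\bigr)
    \leq2\ell^2\Bigl(\frac2\ell\Bigr)^d\log2
    =(8\log2)\,2^{-(d-2)(l-1)}.
\end{equation}
Because $d\geq3$, these bounds sum to at most $16\log2<12$.

Let $M'_\ell=\ell^{-d}\sum_{x\in\Lambda_\ell}\e^{-\im k\cdot x}\sigma_x$, and
fix $\ell=2^r$. By orthogonality,
\[
  \|\tilde\sigma\|^2=\sum_{l=1}^r\|\Pi_l\tilde\sigma\|^2
    +\ell^d\sum_B\Bigl|\ell^{-d}\sum_{x\in B}\tilde\sigma_x\Bigr|^2,
\]
where $B$ ranges over the dyadic cubes of side $\ell$. By \eqref{e:gauge} and
translation invariance, the last square has mean $\mu(|M'_\ell|^2)$ for all
but $O(L^{d-1})$ of these cubes. Take expectations, divide by $L^d$ and let
$L\to\infty$. From \eqref{e:large} and \eqref{e:scale},
\begin{equation}\label{e:block}
  \mu\bigl(|M'_\ell|^2\bigr)\geq13-12=1\qquad\text{for all }\ell=2^r.
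\end{equation}

Wiener's pointwise ergodic theorem says that, for a measure preserving
action of $\Z^d$, the averages of a bounded function over $\Lambda_L$
converge almost surely. Apply it to the action
$(s,z)\mapsto(T_xs,\e^{-\im k\cdot x}z)$, with $z$ uniform on the unit
circle, and to the functions $zs_{0,1}$ and $z\sigma_0$. It follows that the
limits $M$ and $M'=\lim M'_\ell$ exist $\mu$-almost surely. By
Lemma~\ref{l:ibp}, $M=2M'$. So \eqref{e:block} and bounded convergence give
\[
  \mu(|M|^2)\geq4
\]
for \emph{every} translation invariant Gibbs state $\mu$.

The event $\{|M|<2\}$ is a translation invariant tail event. If it had
positive probability, conditioning on it would give a translation invariant
Gibbs state that violates the last bound. Thus $|M|\geq2$ almost surely.
Finally, a periodic Gibbs state is absolutely continuous with respect to the
average of its finitely many translates, and this average is a translation
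invariant Gibbs state.\qed

\subsection{Quasi-periodic states}\label{s:qp}

We prove Theorem~\ref{t:qp}. The main step is to define an action of the
circle on the set of Gibbs states.

For a box $\Lambda$, let $E_\Lambda$ be the set of edges with both endpoints
in $\Lambda$, and $\partial\Lambda$ the set of edges with exactly one. For a
function $F$ of the spins in $E_\Lambda$, and for \emph{arbitrary complex}
values $\tau$ of the spins in $\partial\Lambda$, set
\[
  W_\Lambda(F|\tau)=\int F\prod_{x\in\Lambda}P(\xi_x)
    \prod_{e\in E_\Lambda}\nu(ds_e),
  \qquad
  \gamma_\Lambda(F|\tau)=\frac{W_\Lambda(F|\tau)}{W_\Lambda(1|\tau)}.
\]
Whatever $F$ is, $W_\Lambda(F|\tau)$ is a polynomial of degree at most $2n$
in each $\tau_e$. If $F=1$ or $F=s_e$ with $e\in E_\Lambda$,
Lemma~\ref{l:exchange} allows us to make the spins in $E_\Lambda$ Gaussian,
and then to rotate them. This gives
\begin{equation}\label{e:covariant}
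  W_\Lambda(1|\e^{\im\theta}\tau)=W_\Lambda(1|\tau),\qquad
  W_\Lambda(s_e|\e^{\im\theta}\tau)=\e^{\im\theta}W_\Lambda(s_e|\tau).
\end{equation}

Define the local function
$F_\Lambda^\theta(s)=\gamma_\Lambda(F|\e^{\im\theta}s_{\partial\Lambda})$. We
claim that if $\Lambda'$ is a box with
$E_\Lambda\cup\partial\Lambda\subset E_{\Lambda'}$, then
\begin{equation}\label{e:consistent}
  \gamma_{\Lambda'}(F|\e^{\im\theta}\tau)
    =\gamma_{\Lambda'}(F_\Lambda^\theta|\tau)
  \qquad\text{for all }\tau\in\C^{\partial\Lambda'}.
\end{equation}
Indeed, $W_{\Lambda'}(F|\e^{\im\theta}\tau)$ is the integral of
\[
  W_\Lambda(F|s_{\partial\Lambda})\prod_{x\in\Lambda'\setminus\Lambda}P(\xi_x)
\]
over the spins in $E_{\Lambda'}\setminus E_\Lambda$, with boundary values
$\e^{\im\theta}\tau$. The integrand has degree at most $4n$ in each of these
spins. Make them Gaussian, rotate them by $\theta$, and return to $\nu$.
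Since $P$ is radial, the boundary values become $\tau$. The first factor
becomes
\[
  W_\Lambda(F|\e^{\im\theta}s_{\partial\Lambda})
    =F_\Lambda^\theta(s)\,W_\Lambda(1|s_{\partial\Lambda}),
\]
by \eqref{e:covariant}. The integral is therefore
$W_{\Lambda'}(F_\Lambda^\theta|\tau)$. Division by
$W_{\Lambda'}(1|\e^{\im\theta}\tau)=W_{\Lambda'}(1|\tau)$ proves
\eqref{e:consistent}.

For a Gibbs state $\mu$ and a local function $F$, choose $\Lambda$ so that
$F$ depends only on the spins in $E_\Lambda$, and set
\[
  (R_\theta\mu)(F)=\mu(F_\Lambda^\theta).
\]
By \eqref{e:consistent} and the Gibbs property of $\mu$, the value does not
depend on $\Lambda$. This functional is positive and normalized, so it
defines a probability measure. It is a Gibbs state, because for large
$\Lambda$ the measure $\gamma_\Lambda(\cdot|\e^{\im\theta}\tau)$ has the
prescribed conditional law on any given finite set of edges.

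The map $R_\theta$ is affine and weakly continuous, and it commutes with
translations. We have $R_0\mu=\mu$, and \eqref{e:consistent} gives
$R_\theta R_{\theta'}=R_{\theta+\theta'}$. By \eqref{e:covariant},
\[
  (R_\theta\mu)(F)=\mu\biggl(
    \frac{W_\Lambda(F|\e^{\im\theta}s_{\partial\Lambda})}
         {W_\Lambda(1|s_{\partial\Lambda})}\biggr)
\]
is a trigonometric polynomial in $\theta$, and
$(R_\theta\mu)(s_e)=\e^{\im\theta}\mu(s_e)$.

Now take a translation invariant Gibbs state. Cover $\C$ by three sectors of
angle $2\pi/3$ with vertex at the origin, and condition on $M$ lying in one
that has positive probability. The result is a Gibbs state $\mu'$, and
$|\mu'(M)|\geq2\cos(\pi/3)=1$ by Theorem~\ref{t:lro}.

The maps $U_y=R_{-k\cdot y}T_y$ form an action of $\Z^d$ on the Gibbs states
by continuous affine maps. Hence any limit point $\mu''$ of the averages
$L^{-d}\sum_{y\in\Lambda_L}U_y\mu'$ is a Gibbs state fixed by every $U_y$.
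Also
\[
  \mu''(s_{0,1})
    =\lim_{L\to\infty}\frac1{L^d}\sum_{y\in\Lambda_L}
      \e^{-\im k\cdot y}\mu'(s_{y,1})
    =\mu'(M).
\]
Choose $\alpha$ so that $\mu_0=R_\alpha\mu''$ satisfies
$\mu_0(s_{0,1})=A$, where $A=|\mu'(M)|\geq1$. Put
$\mu_\theta=R_\theta\mu_0$. Then $T_x\mu_\theta=\mu_{\theta+k\cdot x}$, and
the theorem follows with $p_F(\theta)=\mu_\theta(F)$.\qed

\subsection{The nearest neighbour model}\label{s:nn}

It remains to prove Theorem~\ref{t:nn}. Fix $\beta\geq\beta_0$, and consider
the spin system with $\epsilon=\epsilon(\beta)$.

Let $\hat\mu$ be a Gibbs state of $H$ and let $\Lambda$ be a box. Condition
on everything except the $\Bc$-labels of the edges in $E_\Lambda$ and the
tiles in $\Lambda$. No tile outside $\Lambda$ interacts with these
variables. By \eqref{e:sumtile}, the conditional law of the spins in
$E_\Lambda$ is $\gamma_\Lambda(\cdot|s_{\partial\Lambda})$. So the spins
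under $\hat\mu$ form a Gibbs state of the spin system.

Conversely, start from a Gibbs state of the spin system. Given the spins,
choose all labels and tiles independently. Each label is uniform among those
mapped to its spin, and each tile has probability proportional to
$\e^{-\beta\kappa}$, with $\kappa$ its number of mismatches. The same
computation shows that this lift is a Gibbs state of $H$. Lifting commutes
with translations, and the conditional expectation of a local function of
$\eta$ given the spins is a local function of the spins. Lifting the states
of Theorem~\ref{t:qp} therefore proves the third statement.

Suppose that $\hat\mu$ is periodic. By Theorem~\ref{t:lro} the tail event
$\{|M|\geq2\}$ has probability one. So in almost every extremal component
$\mu$ of $\hat\mu$, the amplitude $M$ is a constant $M_\mu$ with
$|M_\mu|\geq2$. By \eqref{e:eigen}, under $T_y\mu$ it equals
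$\e^{\im k\cdot y}M_\mu$. These values are all different by
\eqref{e:irrational}, so the translates of $\mu$ are mutually singular. In
particular $\hat\mu$ itself is not extremal, which is the first statement.

Finally, take $\hat\mu$ translation invariant. By \eqref{e:eigen} and
\eqref{e:irrational}, the law of $M/|M|$ is invariant under a dense group of
rotations, hence uniform on the circle. So $M_\mu$ takes uncountably many
values among the extremal components. This completes the proof of the second
statement.\qed

\end{document}
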